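\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calO}{\mathcal O}
\newcommand{\hpi}{\widehat\pi_1}

\begin{document}
\title{Aspherical affine varieties and degeneracy of integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Lang--Vojta conjecture for smooth affine surfaces that are algebraic $K(\pi,1)$ spaces with nontrivial fundamental group, with an exceptional set that does not depend on the number field. In arbitrary dimension we prove finiteness of integral points on affine quotients of bounded hyperconvex domains and on negatively curved affine varieties, provided the group is residually finite. The proofs apply the Ru--Vojta inequality on \'etale covers. We also obtain the Green--Griffiths--Lang conjecture for the same surfaces.
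\end{abstract}
\thanks{2020 {\it Mathematics Subject Classification.} 11J87, 14G05, 14F35, 32Q45.}
\maketitle

\section{Introduction}

The aim of this paper is to extend Siegel's theorem to higher dimensional varieties that are governed by their fundamental group. Every smooth affine curve is a $K(\pi,1)$ space, and Siegel's theorem says that its integral points are finite in number as soon as $\pi$ is nontrivial and the Euler characteristic is nonzero. In higher dimension, the Lang--Vojta conjecture predicts that integral points on a variety of log general type are never Zariski dense, and Lang predicts finiteness on hyperbolic affine varieties \cite{La74,La86,Vo87}. Both statements are open already for affine surfaces.

The known cases rely on some algebraic structure given in advance. Faltings and Vojta need a map to a semiabelian variety \cite{Fa94,Vo96}. Faltings' finiteness theorem for abelian varieties applies to moduli spaces, and in particular to Shimura varieties of abelian type \cite{Ul}. The Subspace Theorem method of Corvaja--Zannier, Levin and Autissier needs many boundary components with good positivity \cite{CZ04,Le,Au}. Examples with irreducible boundary are constructed in \cite{Fa02,AM,CGMP}. If one assumes only that the fundamental group is large, what is known is that integral points of bounded height are sparse, by Ellenberg--Lawrence--Venkatesh and Brunebarbe--Maculan \cite{ELV,BM} (see also \cite{Ch}). Such estimates do not exclude Zariski density.

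Let $U$ be a smooth variety over a number field $k\subset\CC$. We write $\pi_1(U)$ for the fundamental group of $U(\CC)$, and $\hpi(U)$ for its profinite completion, which is the geometric \'etale fundamental group. In this paper $U$ is called \emph{aspherical} if one of the following holds:
\begin{itemize}
\item[(A)] $U$ is an algebraic $K(\pi,1)$, i.e. the natural map $H^*(\hpi(U),M)\to H^*(U(\CC),M)$ is bijective for every finite $\hpi(U)$-module $M$; or
\item[(T)] the universal cover of $U(\CC)$ is contractible and $\pi_1(U)$ is residually finite.
\end{itemize}
Our first result is the strong form of the Lang--Vojta conjecture for aspherical affine surfaces with nontrivial fundamental group.

\begin{theorem}\label{surfaces}
Let $U$ be a smooth aspherical affine surface of log general type over a number field, with $\hpi(U)\neq1$. Then $U$ is arithmetically pseudo-hyperbolic: there is a proper closed subset $Z\subset U$ such that every set of integral points, over any number field, has only finitely many elements outside $Z$.
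\end{theorem}

There is no hypothesis on the boundary or on the Albanese map, and the group is not assumed to have any linear representation with infinite image. The case $\hpi(U)=1$, which contains the contractible surfaces of log general type, is not reached by our argument. The exceptional set has the expected description.

\begin{corollary}\label{curves}
In the setting of Theorem \ref{surfaces}, only finitely many closed curves in $U_{\overline\Q}$ have normalization $\mathbb A^1$ or $\Gm$, and every set of integral points has only finitely many elements outside these curves.
\end{corollary}
\begin{proof}
Such a curve carries an infinite set of integral points over some number field, so it lies in $Z$. Siegel's theorem applies to the other curves in $Z$.
\end{proof}

In arbitrary dimension we have a topological criterion. A \emph{meridian} of a boundary component is a small loop around it.

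\begin{theorem}\label{meridians}
Let $U=X\setminus D$ be a smooth aspherical affine variety over a number field, with $X$ smooth projective and $D$ a simple normal crossing divisor. Suppose that $\chi(U)\ne0$, and that the meridian of every component of $D$ is nontrivial in $\hpi(U)$. Then $U$ is arithmetically pseudo-hyperbolic.
\end{theorem}

Here $\chi$ is the topological Euler characteristic. The examples $\Gm^n$ and $\mathbb A^n$ show that neither of the last two hypotheses can be omitted.

Finally we obtain finiteness for the two classical sources of hyperbolicity, bounded domains and negative curvature. Recall that a bounded domain $\Omega\subset\CC^n$ is \emph{hyperconvex} if it has a continuous plurisubharmonic function $u<0$ such that $\{u\le c\}$ is compact for all $c<0$. Bounded convex domains and Teichm\"uller spaces are examples.

\begin{theorem}[Compare with \cite{Ul}]\label{domains}
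Let $U$ be a smooth affine variety over a number field. Suppose that $U(\CC)$ has a Galois covering space which is biholomorphic to a bounded hyperconvex domain and has residually finite deck group. Then every set of integral points on $U$ is finite.
\end{theorem}

\begin{theorem}\label{curvature}
Let $U$ be a smooth affine variety over a number field, with $\pi_1(U)$ residually finite. Suppose that $U(\CC)$ has a complete K\"ahler metric with nonpositive sectional curvature, and with holomorphic sectional curvature bounded above by a negative constant. Then every set of integral points on $U$ is finite.
\end{theorem}

Residual finiteness holds for all finitely generated linear groups. We do not know how to remove this hypothesis. None of the results is effective.

\medskip
\paragraph{\texttt{Ideas of the proof}}
Corvaja and Zannier \cite{CZ02} proved Siegel's theorem by passing to an \'etale cover with many points at infinity, and Faltings \cite{Fa02} used an \'etale cover to split an irreducible boundary curve on a surface. We use this device in the tower of all covers. If a boundary component breaks into $r$ conjugate pieces, the constant $\beta$ of each piece tends to infinity with $r$. The Ru--Vojta inequality therefore gives degeneracy, unless some component has a bounded number of pieces in all covers.

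The meridian of such a component is central in an open subgroup of $\hpi$. For aspherical varieties with $\chi\ne0$ this forces it to be trivial, by a version of Gottlieb's theorem \cite{Go}. On a surface we then use asphericity a second time. All classes of degree two extend across the component, so the Gysin sequence bounds the genus of its preimages by the irregularity of the covers, and Faltings' theorem applies. For Theorems \ref{domains} and \ref{curvature} we exclude central meridians by means of their displacement function, in the spirit of Lin's Liouville theorems for coverings \cite{Li}.

\medskip
Section \ref{sec:prelim} fixes the notation for integral points and describes the boundary of an \'etale cover. Section \ref{sec:RV} recalls the Ru--Vojta theorem and a consequence of Faltings' theorem. In Section \ref{sec:key} we estimate $\beta$ and prove the general criterion. Theorems \ref{surfaces} and \ref{meridians} are proved in Section \ref{sec:asph}, and Theorems \ref{domains} and \ref{curvature} in Section \ref{sec:hyp}. Section \ref{sec:analytic} treats entire curves.

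\section{Integral points and \'etale covers}\label{sec:prelim}

Varieties are geometrically irreducible, and we replace $k$ by a finite extension whenever it is convenient. We refer to \cite[Chapter 1]{Vo87} for Weil functions and heights.

Let $U=X\setminus D$, with $X$ projective and $D$ an effective Cartier divisor. Let $S$ be a finite set of places of $k$ containing the Archimedean ones, let $\lambda_{D,v}$ be Weil functions for $D$, and put $m_{D,S}=\sum_{v\in S}\lambda_{D,v}$. A set $R\subset U(k)$ is \emph{$S$-integral} if there are constants $\gamma_v$, almost all zero, with $\lambda_{D,v}\le\gamma_v$ on $R$ for all $v\notin S$. On such a set
\begin{equation}\label{integral}
m_{D,S}=h_D+O(1).
\end{equation}
The notion does not depend on the compactification. Morphisms send integral sets to integral sets, and the rational points in the preimage of an integral set under a proper morphism form an integral set.

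\begin{definition}
The variety $U$ is \emph{arithmetically pseudo-hyperbolic} if there is a proper closed subset $Z\subset U$ such that $R\setminus Z$ is finite for all finite extensions $k'/k$, all $S$, and all $S$-integral sets $R\subset U(k')$. It is \emph{arithmetically hyperbolic} if one can take $Z=\emptyset$.
\end{definition}

By a \emph{cover} we mean a connected finite \'etale cover. Covers correspond to open subgroups of $\hpi(U)$, and each is defined over a number field.

\begin{lemma}\label{CW}
If some cover of $U$ is arithmetically pseudo-hyperbolic, then so is $U$.
\end{lemma}
\begin{proof}
By the Chevalley--Weil theorem, the full preimage of an integral set is defined over a single number field, and it is again integral. So the image of the exceptional set of the cover is an exceptional set for $U$.
\end{proof}

For the rest of this section, $X$ is smooth projective of dimension $n\geq 1$, and $D=D_1+\dots+D_q$ is a simple normal crossing divisor with irreducible components $D_i$. Put $D_i^\circ=D_i\setminus\bigcup_{j\ne i}D_j$, and let $T_i\subset U(\CC)$ be a punctured tubular neighbourhood of $D_i^\circ$. It is an oriented bundle of punctured discs over $D_i^\circ$, so the class $\mu_i$ of a fibre is central in $\pi_1(T_i)$. After joining $T_i$ to the base point, we also write $\mu_i$ for its images in $\pi_1(U)$ and $\hpi(U)$. This is the meridian of $D_i$.

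\begin{definition}
The \emph{decomposition group} $P_i$ of $D_i$ is the closure of the image of $\pi_1(T_i)$ in $\hpi(U)$.
\end{definition}

Thus $\mu_i$ is a central element of $P_i$.

\begin{lemma}\label{boundary}
Let $V\to U$ be a Galois cover with group $G$, let $p:Y\to X$ be the normalization of $X$ in $V$, and let $r_i$ be the index in $G$ of the image of $P_i$. Then the following hold.
\begin{enumerate}
\item[{\rm(i)}] $Y$ is Cohen--Macaulay.
\item[{\rm(ii)}] $p^*D_i=D_{i1}+\dots+D_{ir_i}$, where the $D_{ij}$ are pairwise disjoint nonzero effective Cartier divisors, permuted transitively by $G$.
\item[{\rm(iii)}] The divisors $D_{ij}$, for all $i$ and $j$, intersect properly, i.e. the local equations of those passing through any given point form a regular sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a polydisc centred at $x\in X$ in which $D=\{z_1\cdots z_s=0\}$. Each connected component of its preimage in $Y$ is the quotient of a Kummer cover $z_1=w_1^e,\dots,z_s=w_s^e$ by a subgroup of the Galois group. Hence $Y$ has finite quotient singularities, which gives (i).

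The same description shows that $p^{-1}(D_i)$ is analytically irreducible at each of its points. Its irreducible components are therefore disjoint, and the part of $p^*D_i$ supported on one of them is Cartier. These components correspond to the connected components of $p^{-1}(T_i)$, and so to the cosets of the image of $P_i$ in $G$. This gives (ii).

The $D_{ij}$ through a given point have distinct indices $i$. Since $p$ is finite, any $s$ of them meet in codimension $s$. Now (iii) follows from (i).
\end{proof}

\section{The theorems of Ru--Vojta and Faltings}\label{sec:RV}

For an ample Cartier divisor $L$ and a nonzero effective Cartier divisor $E$ on a projective variety $Y$, set
\[
\beta_{L,E}=\liminf_{N\to\infty}\frac{\sum_{m\ge1}h^0(Y,NL-mE)}{N\,h^0(Y,NL)}.
\]

\begin{theorem}[{\cite[General Theorem]{RV}, \cite[Section 3]{RTW}}]\label{RuVojta}
Let $Y$ be a projective variety over $k$, let $L$ be ample, and let $E_1,\dots,E_s$ be nonzero effective Cartier divisors intersecting properly. For every $\epsilon>0$ there is a proper closed subset $Z\subset Y$ with the following property. For every finite extension $k'/k$ and every finite set $S$ of places of $k'$,
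\[
\sum_{j=1}^s\beta_{L,E_j}\,m_{E_j,S}(y)\le(1+\epsilon)h_L(y)+O(1)\qquad\text{for }y\in Y(k')\setminus Z.
\]
\end{theorem}

The inequality is due to Ru and Vojta. We use it in the form given by Rousseau, Turchet and Wang, where $Z$ is independent of $k'$ and $S$. This rests on Vojta's refinement \cite{Vo89} of the Subspace Theorem.

We also need two facts on a subvariety $W$ of an abelian variety, with $\dim W>0$ and finite stabilizer. By Kawamata \cite{Ka}, the union $Z_W$ of the translates of positive dimensional abelian subvarieties contained in $W$ is a proper closed subset of $W$. By Faltings \cite{Fa94}, $W\setminus Z_W$ has finitely many points over every number field. The following consequence is standard.

\begin{proposition}\label{irregular}
Let $V$ be a smooth affine surface of log general type over $k$, with a smooth projective compactification $Y$ such that $b_1(Y)\ge6$. Then $V$ is arithmetically pseudo-hyperbolic.
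\end{proposition}
\begin{proof}
The Albanese variety of $Y$ has dimension at least $3$, so the image of $Y$ is not a translate of an abelian subvariety. Let $W$ be the quotient of this image by the identity component of its stabilizer. Then $\dim W>0$, the stabilizer of $W$ is finite, and we have a dominant morphism $f:V\to W$.

If $\dim W=2$, we take as exceptional set the union of $f^{-1}(Z_W)$ and of the curves contracted by $f$.

If $\dim W=1$, then $Z_W=\emptyset$, and an integral set lies in finitely many fibres of $f$. By Iitaka's easy addition inequality \cite[Chapter 11]{Ii}, all but finitely many fibres are disjoint unions of smooth affine curves of negative Euler characteristic. Siegel's theorem applies to these, and we take as exceptional set the union of the remaining fibres.
\end{proof}

\section{A criterion for degeneracy}\label{sec:key}

All our theorems will be deduced from the following statement.

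\begin{theorem}\label{key}
Let $X$ be a smooth projective variety over $k$, let $D=D_1+\dots+D_q$ be a big simple normal crossing divisor, and let $U=X\setminus D$. If every decomposition group $P_i$ has infinite index in $\hpi(U)$, then $U$ is arithmetically pseudo-hyperbolic.
\end{theorem}

Note that $D$ is big whenever $U$ has a generically finite morphism to an affine space, since the coordinates have poles only along $D$.

\subsection{Estimating \texorpdfstring{$\beta$}{beta}}
Fix a very ample divisor $A$ on $X$ such that $A+D_i$ is very ample for all $i$.

\begin{lemma}\label{beta}
In the setting of Lemma \ref{boundary}, let $L=p^*A$ and let $t$ be a positive integer. If
\begin{equation}\label{many}
r_i\ \ge\ 2nt(t+1)^{n-1}\,\frac{A^{n-1}\cdot D_i}{A^n},
\end{equation}
then $\beta_{L,D_{ij}}\ge t/2$ for all $j$.
\end{lemma}
\begin{proof}
Put $E=D_{ij}$ and $F=p^*D_i$, viewed as subschemes of $Y$. Let $0\le s<tN$. Restriction to $E$ gives
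\begin{equation}\label{step}
h^0(Y,NL-sE)-h^0(Y,NL-(s+1)E)\le h^0(E,NL-sE).
\end{equation}
Since $F-E$ is disjoint from $E$, the sheaves $\calO(E)$ and $\calO(F)$ agree on $E$. The divisor $NL-sF$ is pulled back from $X$, and $G$ permutes the $r_i$ connected components of $F$ transitively. Hence
\begin{equation}\label{share}
h^0(E,NL-sE)=\frac1{r_i}\,h^0(F,NL-sF).
\end{equation}
The divisor $tNA+sD_i=s(A+D_i)+(tN-s)A$ has a section that does not vanish identically on $D_i$. Its pullback is not a zero divisor on $F$, because $F$ has no embedded components by Lemma \ref{boundary}(i). Multiplying by it, we get
\begin{equation}\label{compare}
h^0(F,NL-sF)\le h^0(F,(t+1)NL).
\end{equation}
Combining \eqref{step}, \eqref{share} and \eqref{compare}, we find for $1\le m\le tN$
\[
h^0(Y,NL-mE)\ge h^0(Y,NL)-\frac{tN}{r_i}\,h^0(F,(t+1)NL).
\]
As $L$ is ample, for $N\to\infty$ we have
\[
h^0(Y,NL)\sim|G|\,A^n\frac{N^n}{n!},\qquad
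h^0(F,(t+1)NL)\sim|G|\,(A^{n-1}\cdot D_i)\frac{(t+1)^{n-1}N^{n-1}}{(n-1)!}.
\]
So \eqref{many} gives $h^0(Y,NL-mE)\ge(\frac12-o(1))\,h^0(Y,NL)$, uniformly for $1\le m\le tN$. Summing over $m$ proves the lemma.
\end{proof}

The point of Lemma \ref{beta} is that the bound \eqref{many} involves neither the degree nor the ramification of the cover.

\subsection{Proof of Theorem \ref{key}}
\begin{proof}
Since $D$ is big, there are a positive integer $c$ and an effective divisor $B$ with $cD\sim A+B$. Put $t=6c$.

The subgroup $P_i$ is closed and has infinite index. Hence the index of $P_iH$ is unbounded as $H$ runs through the open normal subgroups of $\hpi(U)$, and it can only increase when $H$ shrinks. We can therefore choose one Galois cover $V\to U$ satisfying \eqref{many} for all $i$. Enlarge $k$ so that $Y$ and all the $D_{ij}$ are defined over it.

By Lemma \ref{boundary}(iii), Theorem \ref{RuVojta} applies to $L$ and the divisors $D_{ij}$, with $\epsilon=1$. Let $Z$ be its exceptional set. Proximity functions of effective divisors are bounded below, so Lemma \ref{beta} gives
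\[
3c\,m_{p^*D,S}\le2h_L+O(1)\qquad\text{on }V(k')\setminus Z
\]
for all $k'$ and $S$. On the other hand $h_L\le c\,h_{p^*D}+O(1)$ outside $p^{-1}(B)$. If $R\subset V(k')$ is $S$-integral, then \eqref{integral} yields
\[
3h_L\le2h_L+O(1)\qquad\text{on }R\setminus(Z\cup p^{-1}(B)).
\]
This set is finite by Northcott's theorem. Thus $V$ is arithmetically pseudo-hyperbolic, and we conclude by Lemma \ref{CW}.
\end{proof}

\section{Proof of Theorem \ref{surfaces} and Theorem \ref{meridians}}\label{sec:asph}

Throughout this section $U=X\setminus D$ is smooth, affine and aspherical, with $X$ smooth projective and $D$ a simple normal crossing divisor. For a smooth variety $V$ we put $\Gamma_V=\hpi(V)$ if we are in case (A), and $\Gamma_V=\pi_1(V)$ if we are in case (T). Cohomology of a variety means singular cohomology of its complex points, and cohomology of a profinite group is continuous.

If $V$ is a cover of $U$, then $\Gamma_V$ embeds in $\hpi(V)$, and for every prime $\ell$ the natural map
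\begin{equation}\label{Kpi1}
H^*(\Gamma_V,\F_\ell)\longrightarrow H^*(V,\F_\ell)
\end{equation}
is bijective. In case (A) this follows from Shapiro's lemma.

\subsection{Key lemmas}
In case (T) the first lemma is Gottlieb's theorem \cite{Go}. We include a proof that covers both cases.

\begin{lemma}\label{centre}
Suppose that $\chi(U)\ne0$. Then $\Gamma_V$ has trivial centre for every cover $V$ of $U$.
\end{lemma}
\begin{proof}
Let $z\ne1$ be central in $\Gamma_V$. Choose a Galois cover $V'\to V$ in whose group $z$ has a nontrivial image $\sigma$. Under \eqref{Kpi1}, the action of $\sigma$ on $H^*(V',\F_\ell)$ is induced by conjugation by $z$ on $\Gamma_{V'}$, so it is trivial. As this holds for all $\ell$, the action on $H^*(V',\Q)$ is trivial too. The Lefschetz number of $\sigma$ is thus $\chi(V')=\deg(V'/U)\,\chi(U)\ne0$.

But $V(\CC)$ has the homotopy type of a finite cell complex, and $\sigma$ fixes no cell of the corresponding covering complex. So its Lefschetz number is zero, a contradiction.
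\end{proof}

\begin{corollary}\label{trivial}
Suppose that $\chi(U)\ne0$.
\begin{enumerate}
\item[{\rm(i)}] If $P_i$ has finite index in $\hpi(U)$, then $\mu_i=1$ in $\Gamma_U$.
\item[{\rm(ii)}] If $\hpi(U)\ne1$, then $\hpi(U)$ has no open abelian subgroup. In particular it is infinite.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) The subgroup $P_i$ is open. Let $V$ be the corresponding cover. Then $\mu_i\in\Gamma_V\subset P_i$, so $\mu_i$ is central in $\Gamma_V$.

(ii) Let $V$ correspond to an open abelian subgroup. Then $\Gamma_V=1$ by Lemma \ref{centre}, and \eqref{Kpi1} gives $1=\chi(V)=\deg(V/U)\,\chi(U)$. Hence $V=U$ and $\hpi(U)=1$.
\end{proof}

The next two lemmas deal with a trivial meridian on a surface. Suppose that $\dim U=2$ and that $\mu_i=1$ in $\Gamma_U$, and put $U^+=U\cup D_i^\circ$. The map $\pi_1(U)\to\pi_1(U^+)$ is surjective, and its kernel is normally generated by $\mu_i$. So $\Gamma_U\to\Gamma_{U^+}$ is an isomorphism in both cases (A) and (T). Consequently every Galois cover $V\to U$ extends to an \'etale Galois cover $V^+\to U^+$, and $\Gamma_V\to\Gamma_{V^+}$ is an isomorphism.

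The complement $V^+\setminus V$ is a smooth curve. We choose a connected component $C_V$ of it, and let $g_V$ be the genus of the smooth completion $\overline C_V$. The curve $C_V$ is a Galois cover of $D_i^\circ$, whose group is conjugate to the image of $P_i$ in $\mathrm{Gal}(V/U)$.

\begin{lemma}\label{genus}
In this situation, $b_1(Y)\ge2g_V$ for every smooth projective compactification $Y$ of $V^+$.
\end{lemma}
\begin{proof}
We use coefficients in $\F_\ell$, for a prime $\ell$ such that $H_1(Y,\mathbb Z)$ has no $\ell$-torsion. Put $B=V^+\setminus V$. The isomorphism \eqref{Kpi1} factors as
\[
H^2(\Gamma_V)=H^2(\Gamma_{V^+})\longrightarrow H^2(V^+)\longrightarrow H^2(V).
\]
So the first arrow of the exact Gysin sequence
\[
H^2(V^+)\longrightarrow H^2(V)\longrightarrow H^1(B)\longrightarrow H^3(V^+)
\]
is surjective, and the last one is injective. By Poincar\'e duality, the restriction $H^1_c(V^+)\to H^1_c(B)$ is surjective. Hence the top arrow of the commutative diagram
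\[
\begin{array}{ccc}
H^1_c(V^+)&\longrightarrow&H^1_c(C_V)\\
\downarrow&&\downarrow\\
H^1(Y)&\longrightarrow&H^1(\overline C_V)
\end{array}
\]
is surjective. So is the right arrow, since $\overline C_V\setminus C_V$ is finite. Therefore the bottom arrow is surjective, which gives the inequality.
\end{proof}

\begin{lemma}\label{growth}
Suppose that $\dim U=2$, $\chi(U)\ne0$ and $\hpi(U)\ne1$. If some $P_i$ has finite index, then some cover of $U$ has a smooth projective compactification $Y$ with $b_1(Y)\ge6$.
\end{lemma}
\begin{proof}
We have $\mu_i=1$ by Corollary \ref{trivial}(i). By Lemma \ref{genus} it is enough to find a Galois cover with $g_V\ge3$.

Assume first that $g_V\le1$ for all $V$. The image of $P_i$ in $\mathrm{Gal}(V/U)$ acts faithfully on a curve isomorphic to $\overline C_V$. A finite group of automorphisms of a curve of genus at most $1$ has an abelian subgroup of index at most $12$. In genus $0$ this follows from the list of finite subgroups of $\mathrm{PGL}_2(\CC)$, and in genus $1$ one takes the translations. Let $H$ be the intersection of the open subgroups of index at most $12$ in $P_i$. There are finitely many of them, since $P_i$ is topologically finitely generated, so $H$ is open in $\hpi(U)$. Its image in every $\mathrm{Gal}(V/U)$ is abelian, so $H$ is abelian. This contradicts Corollary \ref{trivial}(ii).

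Hence $g_V\ge2$ for some $V$. The group $P_i$ is infinite, again by Corollary \ref{trivial}(ii). So there is a Galois cover $V'$ of $U$ dominating $V$ in whose group $P_i$ has a strictly larger image. Then $\overline C_{V'}$ maps onto $\overline C_V$ with degree at least $2$, and the Riemann--Hurwitz formula gives $g_{V'}\ge3$.
\end{proof}

\subsection{Proof of Theorem \ref{surfaces} and Theorem \ref{meridians}}

\begin{proof}[Proof of Theorem \ref{meridians}]
The divisor $D$ is big because $U$ is affine. By Corollary \ref{trivial}(i) every $P_i$ has infinite index, so Theorem \ref{key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
A smooth affine surface of log general type has $\chi(U)>0$. This is a consequence of the logarithmic Miyaoka--Yau inequality, see \cite{MT,GP}. Choose a simple normal crossing compactification of $U$. If all the $P_i$ have infinite index, we apply Theorem \ref{key}. Otherwise, consider the cover given by Lemma \ref{growth}. It is again affine and of log general type, so it is arithmetically pseudo-hyperbolic by Proposition \ref{irregular}. We conclude by Lemma \ref{CW}.
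\end{proof}

\section{Proof of Theorem \ref{domains} and Theorem \ref{curvature}}\label{sec:hyp}

To get finiteness we have to apply Theorem \ref{key} to all subvarieties, and these need not be aspherical. We replace Lemma \ref{centre} by an analytic argument. Let $\Delta^*$ be the punctured unit disc, and let $\HH\to\Delta^*$, $\tau\mapsto e^{2\pi i\tau}$, be its universal cover, with the hyperbolic metric $|d\tau|/\operatorname{Im}\tau$.

We will use the following fact: a subharmonic function $u$ on $\Delta^*$ with $u(z)\le o(\log(1/|z|))$ as $z\to0$ is bounded above near $0$, and so extends subharmonically across $0$. It follows from the maximum principle applied to $u+\epsilon\log|z|$.

\subsection{A general statement}

\begin{proposition}\label{general}
Let $U$ be a smooth affine variety over $k$, and let $\Omega\to U(\CC)$ be a connected Galois covering space with residually finite group $\Gamma$. Suppose that $\Omega$ has a continuous $\Gamma$-invariant distance $d$, and that
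\begin{enumerate}
\item[{\rm(i)}] $d^2$ is plurisubharmonic on $\Omega\times\Omega$;
\item[{\rm(ii)}] there is $c>0$ such that every holomorphic map $\HH\to(\Omega,d)$ is $c$-Lipschitz;
\item[{\rm(iii)}] every holomorphic map $\Delta^*\to\Omega$ sends $\{0<|z|\le1/2\}$ into a compact subset of $\Omega$.
\end{enumerate}
Then $U$ is arithmetically hyperbolic.
\end{proposition}
\begin{proof}
Suppose that there is an infinite integral set. After enlarging $k$, some closed subvariety $W_0\subset U$ of positive dimension has a Zariski dense integral set. Choose a resolution $W\to W_0$ and write $W=X\setminus D$, with $X$ smooth projective and $D$ a simple normal crossing divisor. The morphism $W\to U$ is proper, $D$ is big, and $W$ has a Zariski dense integral set. By Theorem \ref{key}, some component $D_i$ has a decomposition group $P_i$ of finite index in $\hpi(W)$.

Let $\widetilde W$ be the universal cover of $W(\CC)$. The morphism $W\to U$ lifts to a holomorphic map $f:\widetilde W\to\Omega$, equivariant for a homomorphism $\rho:\pi_1(W)\to\Gamma$. Let $\Lambda\subset\pi_1(W)$ be the preimage of $P_i$, and put $g=\rho(\mu_i)$. For $\gamma\in\Lambda$, the commutator $[\mu_i,\gamma]$ is trivial in every finite quotient of $\pi_1(W)$. Since $\Gamma$ is residually finite, it follows that $g$ commutes with $\rho(\Lambda)$. So the function
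\[
\psi(w)=d\big(f(w),\,g f(w)\big)
\]
is $\Lambda$-invariant. It descends to the cover $W'=\widetilde W/\Lambda$ of $W$, and $\psi^2$ is plurisubharmonic by (i).

We claim that $\psi$ is constant. Let $j:\Delta^*\to W'$ be holomorphic, with lift $\tilde\jmath:\HH\to\widetilde W$. By (ii) both $f\tilde\jmath$ and $gf\tilde\jmath$ are $c$-Lipschitz. Hence $\psi\tilde\jmath$ is $2c$-Lipschitz, and
\[
\psi(j(z))=O\big(\log\log(1/|z|)\big)\qquad\text{as }z\to0.
\]
It follows that the pullback of $\psi^2$ to the normalization of an irreducible algebraic curve in $W'$ extends to a subharmonic function on its completion. This pullback is therefore constant. Any two points of $W'$ lie on such a curve, which proves the claim.

Now let $j:\Delta^*\to W$ be a small punctured holomorphic disc transverse to $D_i^\circ$. It has a lift with $\tilde\jmath(\tau+1)=\mu_i\tilde\jmath(\tau)$. By (ii),
\[
\psi(\tilde\jmath(\tau))=d\big(f\tilde\jmath(\tau),f\tilde\jmath(\tau+1)\big)\le\frac{c}{\operatorname{Im}\tau}.
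\]
So $\psi=0$. The deck transformation $g$ thus has a fixed point, and $g=1$. Then $f\tilde\jmath$ descends to a holomorphic map $\Delta^*\to\Omega$. By (iii), the image of $j(z)$ in $U(\CC)$ stays in a compact set as $z\to0$. Since $W\to U$ is proper, $j(z)$ stays in a compact subset of $W(\CC)$. This is absurd, because $j(z)$ tends to a point of $D_i$.
\end{proof}

\subsection{Proof of Theorem \ref{domains} and Theorem \ref{curvature}}
In both cases we check the hypotheses of Proposition \ref{general}.

\begin{proof}[Proof of Theorem \ref{domains}]
Let $\Omega$ be the domain, and put
\[
d(x,y)=\sup\big\{|\phi(x)-\phi(y)|\ :\ \phi\text{ holomorphic on }\Omega,\ |\phi|<1\big\}.
\]
This is a distance because $\Omega$ is bounded, and it is invariant under all automorphisms. It is continuous by Cauchy's estimates. So $d^2$ is a continuous supremum of plurisubharmonic functions, which gives (i). The Schwarz--Pick lemma gives (ii).

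Let $u<0$ be as in the definition of hyperconvexity, and let $j:\Delta^*\to\Omega$ be holomorphic. The negative subharmonic function $u\circ j$ extends across $0$. On $\{0<|z|\le1/2\}$ it is therefore bounded above by its maximum on $\{|z|=1/2\}$, which is negative. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{curvature}]
Let $\Omega$ be the universal cover and $d$ its Riemannian distance. As $\Omega$ is complete, simply connected and nonpositively curved, $d^2$ is smooth and geodesically convex on $\Omega\times\Omega$. Smooth convex functions on a K\"ahler manifold are plurisubharmonic, which gives (i). The Ahlfors--Schwarz lemma gives (ii).

Fix $o\in\Omega$ and let $j:\Delta^*\to\Omega$ be holomorphic. The function $d(o,j(z))^2$ is subharmonic by (i), and it is $O((\log\log(1/|z|))^2)$ by (ii). So it is bounded on $\{0<|z|\le1/2\}$. Closed balls in $\Omega$ are compact by completeness, which gives (iii).
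\end{proof}

\section{Degeneracy of entire curves}\label{sec:analytic}

We end with the analytic counterparts of Theorems \ref{surfaces} and \ref{meridians}. A complex variety is \emph{Brody pseudo-hyperbolic} if the images of all nonconstant holomorphic maps from $\CC$ lie in one proper Zariski closed subset.

\begin{theorem}\label{brody}
Let $U$ be a smooth aspherical complex affine variety. Suppose that either
\begin{itemize}
\item[{\rm(i)}] $U$ is a surface of log general type with $\hpi(U)\ne1$; or
\item[{\rm(ii)}] $\chi(U)\ne0$, and all the meridians of some simple normal crossing compactification are nontrivial in $\hpi(U)$.
\end{itemize}
Then $U$ is Brody pseudo-hyperbolic.
\end{theorem}

We use the analytic form of Theorem \ref{RuVojta}, with the usual notation of Nevanlinna theory.

\begin{theorem}[{\cite[General Theorem]{RV}, \cite[Section 7]{RTW}}]\label{RuVojta2}
Let $Y$, $L$ and $E_1,\dots,E_s$ be as in Theorem \ref{RuVojta}, but defined over $\CC$. For every $\epsilon>0$ there is a proper closed subset $Z\subset Y$ such that every nonconstant holomorphic map $f:\CC\to Y$ with $f(\CC)\not\subset Z$ satisfies
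\[
\sum_{j=1}^s\beta_{L,E_j}\,m_f(r,E_j)\le(1+\epsilon)T_{L,f}(r)
\]
for all $r$ outside a set of finite measure.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{brody}]
Entire curves lift to covers, so it is enough to treat one cover of $U$. Lemmas \ref{boundary} and \ref{beta}, and the lemmas of Section \ref{sec:asph}, hold over $\CC$.

Suppose that all the $P_i$ have infinite index, which is always so in case (ii). Take $c$, $B$, $V$ and $L$ as in the proof of Theorem \ref{key}, and apply Theorem \ref{RuVojta2} to the $D_{ij}$ with $\epsilon=1$. Let $f:\CC\to V$ be nonconstant, with image not contained in $Z\cup p^{-1}(B)$. Since $f$ omits $p^*D$, the First Main Theorem gives
\[
3T_{L,f}(r)\le3c\,m_f(r,p^*D)+O(1)\le2T_{L,f}(r)+O(1)
\]
outside a set of finite measure. This is impossible, as $T_{L,f}(r)\to\infty$.

Otherwise we are in case (i). Lemma \ref{growth} gives a cover $V$ with a dominant morphism $V\to W$ as in the proof of Proposition \ref{irregular}. By the Bloch--Ochiai theorem \cite{Ka}, every entire curve in $W$ is constant or lies in $Z_W$. Curves of negative Euler characteristic carry no nonconstant entire curve. So all nonconstant entire curves in $V$ lie in the exceptional set constructed in that proof.
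\end{proof}

In particular, a surface as in Theorem \ref{surfaces} contains only finitely many complex curves with normalization $\mathbb A^1$ or $\Gm$. They are therefore defined over $\overline\Q$, and by Picard's theorem they contain every nonconstant entire curve. Together with Corollary \ref{curves}, this shows that the arithmetic and the analytic exceptional sets of these surfaces coincide, as Lang conjectured.

\end{document}
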